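\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nd}[1]{\lVert #1\rVert_{\Z}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\enc}{enc}

\title{Tight bounds for the Chv\'atal rank of polytopes in the 0/1 cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the cutting-plane procedure of Gomory and Chv\'atal, one round takes all inequalities with integer coefficients that are valid for a polytope and rounds down their right-hand sides. The number of rounds needed to reach the convex hull of the integer points is the \emph{Chv\'atal rank} of the polytope.

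We study this quantity for polytopes contained in $[0,1]^n$. Our main result is that their rank is $\Oh(n^2)$. This improves the $\Oh(n^2\log n)$ bound of Eisenbrand and Schulz [IPCO 1999] and matches the $\Omega(n^2)$ lower bound of Rothvo{\ss} and Sanit\`a [IPCO 2013].

The proof rests on a pigeonhole argument that resembles the counting bound for \emph{detecting matrices}, the coin-weighing device that Bonamy et al.\ [2016] used to gain a logarithmic factor in a hardness reduction. We show that the scales at which a normal vector is hard to approximate index the columns of a detecting matrix, so there cannot be many of them. We also determine the number of rounds needed for a single inequality. In the worst case it is $\Theta(n\min\{n,\ell\})$ for $\ell$-bit coefficients, and $\Theta(n\min\{n,r\log r\})$ when the normal vector is a linear combination of $r$ zero-one vectors. In the second bound, the logarithm is forced by Lindstr\"om's detecting matrices.
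\end{abstract}

\section{Introduction}\label{sec:intro}

Cutting planes are among the oldest tools of integer programming. If $c$ is an integer vector and all points of a polytope $P$ satisfy $c\cdot x\le\delta$, then all integer points of $P$ satisfy $c\cdot x\le\lfloor\delta\rfloor$. This observation goes back to Gomory~\cite{Gomory}. Adding all such cuts at once gives the \emph{Chv\'atal closure} $P'$, and repeating the operation gives a sequence $P=P^{(0)}\supseteq P^{(1)}\supseteq\dots$. Chv\'atal~\cite{Chvatal} proved that after finitely many rounds one reaches the \emph{integer hull} $P_I=\conv(P\cap\Z^n)$; see also Schrijver~\cite{Schrijver}. The smallest $t$ with $P^{(t)}=P_I$ is the \emph{Chv\'atal rank} of $P$. The \emph{depth} of an inequality valid for $P_I$ is the smallest $t$ such that the inequality holds on $P^{(t)}$.

The rank is a classical measure of how far a linear relaxation is from the integer program that it represents. It also has a meaning in proof complexity, since it bounds the number of nested rounding steps that a cutting-plane proof may need~\cite{CCH}. Already in the plane the rank can be arbitrarily large. However, relaxations of combinatorial problems usually lie in the cube $[0,1]^n$, and there the rank is bounded in terms of the dimension.

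The first polynomial bound, $\Oh(n^3\log n)$, is due to Bockmayr, Eisenbrand, Hartmann and Schulz~\cite{BEHS}. Eisenbrand and Schulz~\cite{ES} lowered it to $\Oh(n^2\log n)$. On the other side, Chv\'atal, Cook and Hartmann~\cite{CCH} gave polytopes of rank $n$. For a long time only the constant in this lower bound was improved~\cite{ES,PS}, until Rothvo{\ss} and Sanit\`a~\cite{RS} constructed polytopes of rank $\Omega(n^2)$. As far as we know, the logarithmic gap between~\cite{ES} and~\cite{RS} has been open since then.

The source of the gap is easy to locate. Eisenbrand and Schulz derive an inequality $c\cdot x\le\delta$ one binary digit of $c$ at a time, and they obtain depth $\Oh(n^2+n\log\lVert c\rVert_\infty)$. The coefficients of Rothvo{\ss} and Sanit\`a have $\Theta(n)$ digits, and each digit costs $\Omega(n)$ rounds. But a facet of a 0/1 polytope may need coefficients with $\Theta(n\log n)$ digits, as shown by Alon and V\~u~\cite{AV}. The question is thus whether that many digits can all be expensive.

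\paragraph*{Our contribution.} We show that they cannot. The bound does not require the set to be a polytope.

\begin{theorem}\label{th:main}
Every compact convex set $K\subseteq[0,1]^n$ has Chv\'atal rank at most $22n^2+\Oh(n\log n)$.
\end{theorem}

Together with the lower bound of~\cite{RS}, this settles the order of magnitude.

\begin{corollary}\label{cor:main}
The largest Chv\'atal rank of a polytope contained in $[0,1]^n$ is $\Theta(n^2)$.
\end{corollary}

We also obtain tight bounds for single inequalities. The first one removes the additive term $n^2$ from the depth bound of~\cite{ES}.

\begin{theorem}\label{th:bits}
Let $K\subseteq[0,1]^n$ be compact and convex, and let $\ell\ge1$ be an integer. Every inequality $c\cdot x\le\delta$ valid for $K_I$, with $c\in\Z^n$ and $\lVert c\rVert_\infty\le2^\ell$, has depth $\Oh(n\min\{n,\ell\})$. For all sufficiently large $n$ and $\ell$ this bound is attained, up to a constant factor, for some rational polytope $K$.
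\end{theorem}

Call a linear form $\sum_{i\in S}x_i$ a \emph{counter}. An inequality \emph{uses $r$ counters} if its left-hand side is a real linear combination of $r$ counters, that is, if its normal lies in the row space of a zero-one matrix with $r$ rows. For this parameter a logarithmic factor does occur.

\begin{theorem}\label{th:counters}
Let $K\subseteq[0,1]^n$ be compact and convex, and let $r\ge2$. Every inequality that is valid for $K_I$ and uses $r$ counters has depth $\Oh(n\min\{n,r\log r\})$. For all sufficiently large $n$ and $r$ this bound is attained, up to a constant factor, for some rational polytope $K$.
\end{theorem}

In particular, $\Oh(n/\log n)$ counters already suffice for quadratic depth, and further counters add at most a constant factor. All the results are unconditional.

The main tool is a pigeonhole argument with a counterpart in coin weighing. A zero-one matrix $B$ is \emph{detecting} if the sums $Bf$ determine an unknown vector $f\in\{0,1\}^m$. Lindstr\"om~\cite{Lindstrom} constructed such matrices with $\Oh(m/\log m)$ rows, and by counting no fewer rows will do. Bonamy, Kowalik, Pilipczuk, Soca{\l}a and Wrochna~\cite{BKPSW} turned this into a method for hardness reductions. They replaced many separate clause checks by a logarithmic factor fewer sums, and so obtained a lower bound for multicoloring. Knop, Pilipczuk and Wrochna~\cite{KPW} applied the method to integer programs with few constraints. We use the underlying principle, that one sum with $q$ possible outcomes is worth about $\log q$ binary checks, through Lindstr\"om's construction, which gives the lower bound in Theorem~\ref{th:counters}. An analogue of the counting bound gives our upper bounds.

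Here is an outline of the proof of Theorem~\ref{th:main}. We reach $c$ through integer vectors that approximate $\lambda c$ for geometrically increasing multipliers $\lambda$. The number of rounds spent on a vector is governed by the $\ell_1$ errors of this approximation and the previous one. If $\lambda$ has to be a power of two, the error may be of order $n$ every time. We instead allow any multiplier within a constant factor of $4^{-j}$, and call the smallest possible error the \emph{price} of scale $j$.

Now regard the scales of price greater than $g$ as coins. A set $S$ of coins is weighed by reading the $n$ coordinates of $\sum_{j\in S}4^{-j}c$ modulo $1$, to precision $g/n$. These $n$ weighings determine $S$. Indeed, if two sets gave the same readings, the difference of their multipliers would be a cheap multiplier for one of the coins. Hence there are at most $n\log(n/g)$ coins. This still allows $n\log n$ scales of nonzero price. But the sum of all prices is the integral of this bound over $g$, which is $\Oh(n^2)$.

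Several other ingredients come from earlier work. Scaling the normal vector, and gaining one unit in two rounds by induction on the faces of the cube, are from Eisenbrand and Schulz~\cite{ES}. We run their induction over faces and units simultaneously, so that cheap scales take few rounds. The link between Chv\'atal rank and simultaneous Diophantine approximation is due to Rothvo{\ss} and Sanit\`a~\cite{RS}. Our lower bounds follow their scheme, and the lower bound in Theorem~\ref{th:bits} is essentially theirs with smaller weights. Chains of Diophantine approximations to an objective vector go back to Frank and Tardos~\cite{FT}. Related pigeonhole arguments on subset sums appear in~\cite{ESh,KLM}.

\paragraph*{Outline.} Section~\ref{sec:prelim} contains the definitions and the basic facts on closures and detecting matrices. In Section~\ref{sec:scaling} we construct cheap sequences of approximations. In Section~\ref{sec:cuts} we turn them into cutting planes, which proves Theorem~\ref{th:main} and the upper bounds in Theorems~\ref{th:bits} and~\ref{th:counters}. The matching lower bounds are proved in Section~\ref{sec:lower}.

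\section{Preliminaries}\label{sec:prelim}

\paragraph*{Notation.} Logarithms are binary, except for $\ln$. For $\theta\in\R$, let $\nd{\theta}$ be the distance from $\theta$ to the nearest integer. For $x\in\R^n$, let $\dist(x)=\sum_i\nd{x_i}$ be the $\ell_1$ distance from $x$ to $\Z^n$. Note that $\dist(x)\le n/2$. An affine function is \emph{integral} if its coefficients and its constant term are integers. The all-ones vector is $\one$.

\paragraph*{The Chv\'atal closure.} For a nonempty compact set $K\subseteq\R^n$ define
\[
K'=\Bigl\{x\in K \;:\; a\cdot x\le\bigl\lfloor\max_{y\in K}a\cdot y\bigr\rfloor\ \text{ for all }a\in\Z^n\Bigr\},
\]
and let $\emptyset'=\emptyset$. Put $K^{(0)}=K$ and $K^{(t+1)}=(K^{(t)})'$. The hull $K_I$, the rank and the depth are defined as for polytopes.

The set $K'$ is compact, contains $K\cap\Z^n$, and is convex if $K$ is. Moreover, $K\subseteq L$ implies $K'\subseteq L'$. Since maxima over $K$ are attained, the following holds for every integral affine function $\varphi$ and every $\beta\in\Z$:
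\begin{equation}\label{eq:round}
\text{if $\varphi<\beta+1$ on $K$, then $\varphi\le\beta$ on $K'$.}
\end{equation}

The next lemma says that a cut for a face can be lifted to the whole set. It is standard~\cite{Schrijver,DDV}, and we include the short proof.

\begin{lemma}\label{lem:face}
Let $K$ be compact, let $\varphi$ be an integral affine function that is nonnegative on $K$, and let $G=\{x\in K:\varphi(x)=0\}$. Then $K'\cap G\subseteq G'$. In particular, if $K\subseteq[0,1]^n$ and $F$ is a face of the cube, then $K'\cap F\subseteq(K\cap F)'$.
\end{lemma}

\begin{proof}
Assume that $G\ne\emptyset$. Fix $a\in\Z^n$ and let $\beta=\lfloor\max_{y\in G}a\cdot y\rfloor$. The set $Z=\{x\in K:a\cdot x\ge\beta+1\}$ is compact and disjoint from $G$, so $\varphi$ is bounded away from zero on $Z$. Hence, for a large positive integer $N$, we have $a\cdot x-N\varphi(x)<\beta+1$ on $Z$. The same inequality clearly holds on $K\setminus Z$. By~\eqref{eq:round}, $a\cdot x-N\varphi(x)\le\beta$ on $K'$, so $a\cdot x\le\beta$ on $K'\cap G$.

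For the last claim, let $\varphi$ be the sum of the terms $x_i$ over the coordinates fixed to $0$ in $F$, and of the terms $1-x_i$ over those fixed to $1$.
\end{proof}

We also need the usual bound on the coefficients of an integer hull.

\begin{lemma}\label{lem:normals}
For every nonempty $Y\subseteq\{0,1,\dots,u\}^r$ with $u\ge1$, the polytope $\conv Y$ is defined by inequalities whose normals $y\in\Z^r$ satisfy $\lVert y\rVert_\infty\le(ru)^r$.
\end{lemma}

\begin{proof}
Choose a set $E$ of unit vectors that extends a basis of the direction space of $Y$ to a basis of $\R^r$. The affine hull of $Y$ is the intersection of the hyperplanes obtained by adding to it all but one of the directions in $E$. Within the affine hull, each facet of $\conv Y$ is cut out by the hyperplane that contains the facet and all directions in $E$. Each of these hyperplanes is spanned by $r-1$ vectors that are unit vectors or differences of points of $Y$. By Cramer's rule, it has an integer normal with entries of absolute value at most $(r-1)!\,u^{r-1}$.
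\end{proof}

\paragraph*{Detecting matrices.} A matrix $B\in\{0,1\}^{r\times m}$ is \emph{detecting} if $Bf\ne0$ for every nonzero $f\in\{-1,0,1\}^m$. Equivalently, the map $f\mapsto Bf$ is injective on $\{0,1\}^m$.

\begin{theorem}[Lindstr\"om~\cite{Lindstrom}; Cantor and Mills~\cite{CM}]\label{th:lindstrom}
For every $m$ there is a detecting matrix with $m$ columns and $(2+o(1))\,m/\log m$ rows.
\end{theorem}

For the upper bounds we use a variant in which the weights are real, and the sums are read modulo $1$ with limited precision.

\begin{definition}
Let $0<\eta<1$. A matrix $W\in\R^{r\times m}$ is \emph{$\eta$-detecting} if for every nonzero $f\in\{-1,0,1\}^m$ there is a row $i$ with $\nd{(Wf)_i}>\eta$.
\end{definition}

The counting bound for coin weighing (see Erd\H{o}s and R\'enyi~\cite{ER}) takes the following form.

\begin{lemma}\label{lem:count}
If $W\in\R^{r\times m}$ is $\eta$-detecting, then $m\le r\log(1/\eta)$.
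\end{lemma}

\begin{proof}
Consider the $2^m$ points $Wf$, for $f\in\{0,1\}^m$, in the torus $\R^r/\Z^r$. Any two of them are at $\ell_\infty$ distance greater than $\eta$. Hence the cubes of side $\eta$ centered at these points are disjoint, and $2^m\eta^r\le1$.
\end{proof}

If $B$ is a detecting matrix with $m$ columns, then $B/(2m)$ is $\frac1{3m}$-detecting. So by Theorem~\ref{th:lindstrom}, the logarithm in Lemma~\ref{lem:count} cannot be removed.

\section{Scaling sequences of small cost}\label{sec:scaling}

This section contains the main step of the proof. It concerns a single integer vector and does not involve polytopes.

\begin{definition}
A \emph{scaling sequence} for $c\in\Z^n$ consists of vectors $0=c_0,c_1,\dots,c_L=c$ in $\Z^n$, real numbers $\mu_1,\dots,\mu_L\ge0$, and positive integers $\gamma_1,\dots,\gamma_L$, such that
\[
\lVert c_i-\mu_ic_{i-1}\rVert_1\le\gamma_i\qquad\text{for }i=1,\dots,L.
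\]
Its \emph{cost} is $\gamma_1+\dots+\gamma_L$.
\end{definition}

The zero vector has the trivial sequence, of cost $0$. The rest of the section proves the following.

\begin{theorem}\label{th:scaling}
Let $c\in\Z^n$ be nonzero and let $J=\lceil\log_4(3\lVert c\rVert_\infty)\rceil$. Suppose that $c=A^{\mathsf T}y$, where $y\in\Z^r$ and $A\in\{0,1\}^{r\times n}$ has at most $k$ ones in each column. Then $c$ has a scaling sequence of cost at most
\[
J+\tfrac92\,n\cdot\min\{J,\ r\log(2ek)\}.
\]
In particular, every nonzero $c\in\Z^n$ has a scaling sequence of cost at most $J+11n^2$.
\end{theorem}

The last claim is the case where $A$ is the identity matrix, because $\frac92\log(2e)<11$.

\subsection{Expensive scales}

For $j=0,1,\dots,J$ define the interval of multipliers $I_j$ and the \emph{price} $d_j$ by
\[
I_j=\Bigl[\tfrac23\cdot4^{-j},\ \tfrac43\cdot4^{-j}\Bigr],\qquad d_j=\min_{\lambda\in I_j}\dist(\lambda c).
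\]
We have $d_0=0$ because $1\in I_0$, and $d_j\le n/2$ for all $j$. For $0<g<n/2$, let $T_g=\{j:d_j>g\}$.

\begin{lemma}\label{lem:detect}
The matrix $W$ with columns $4^{-j}y$, for $j\in T_g$, is $\frac{g}{kn}$-detecting.
\end{lemma}

\begin{proof}
Let $f\in\{-1,0,1\}^{T_g}$ be nonzero, and let $j$ be the smallest index with $f_j\neq0$. After negating $f$ if necessary, we have $f_j=1$. Then $Wf=\lambda y$, where $\lambda=\sum_if_i4^{-i}$. Since $\sum_{i>j}4^{-i}\le\frac13\cdot4^{-j}$, we have $\lambda\in I_j$.

Suppose that every coordinate of $\lambda y$ is within $\frac g{kn}$ of an integer. Write $\lambda y=z+\xi$ with $z\in\Z^r$ and $\lVert\xi\rVert_\infty\le\frac g{kn}$. Then $\lambda c=A^{\mathsf T}z+A^{\mathsf T}\xi$. The first term is an integer vector. Each of the $n$ coordinates of the second term has absolute value at most $g/n$. Thus $d_j\le\dist(\lambda c)\le g$, which contradicts $j\in T_g$.
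\end{proof}

\begin{lemma}\label{lem:total}
We have $\sum_{j=1}^Jd_j\le\frac n2\min\{J,\ r\log(2ek)\}$.
\end{lemma}

\begin{proof}
The first bound holds because $d_j\le n/2$. For the second, Lemmas~\ref{lem:count} and~\ref{lem:detect} give $|T_g|\le r\log(kn/g)$. Therefore
\[
\sum_{j=1}^Jd_j=\int_0^{n/2}|T_g|\,dg\le r\int_0^{n/2}\log\frac{kn}{g}\,dg=\frac{rn}{2}\log(2ek).\qedhere
\]
\end{proof}

\subsection{The sequence}

It remains to connect the best approximations at consecutive scales.

\begin{proof}[Proof of Theorem~\ref{th:scaling}]
Let $\lambda_0=1$ and $z_0=c$. For $j=1,\dots,J$, choose $\lambda_j\in I_j$ and $z_j\in\Z^n$ with $\lVert\lambda_jc-z_j\rVert_1=d_j$. By the choice of $J$ we have $\lVert\lambda_Jc\rVert_\infty\le\frac49$, so $z_J=0$.

For $1\le j\le J$, the ratio $\mu=\lambda_{j-1}/\lambda_j$ is positive and at most $8$. Hence
\[
\lVert z_{j-1}-\mu z_j\rVert_1\le\lVert z_{j-1}-\lambda_{j-1}c\rVert_1+\mu\lVert\lambda_jc-z_j\rVert_1\le d_{j-1}+8d_j.
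\]
So $z_J,z_{J-1},\dots,z_0$ is a scaling sequence for $c$, in which the step from $z_j$ to $z_{j-1}$ costs $\lfloor d_{j-1}+8d_j\rfloor+1$. The total cost is at most $J+9\sum_{j=1}^Jd_j$, and Lemma~\ref{lem:total} gives the claimed bound.
\end{proof}

\section{From scaling sequences to cutting planes}\label{sec:cuts}

We now show that each unit of cost can be paid for with two rounds. The basic step is the following lemma, a version of an argument of Eisenbrand and Schulz~\cite{ES}.

\begin{lemma}\label{lem:unit}
Let $Q\subseteq[0,1]^n$ be compact, let $F$ be a face of the cube of positive dimension, and let $a\in\Z^n$ and $\beta\in\Z$. Suppose that $a\cdot x\le\beta$ on $Q\cap F$, and that $a\cdot x<\beta$ on $Q\cap H$ for every facet $H$ of $F$. Then $a\cdot x\le\beta-1$ on $Q^{(2)}\cap F$.
\end{lemma}

\begin{proof}
Let $R=Q\cap F$ and $G=\{x\in R:a\cdot x=\beta\}$. Pick a coordinate $i$ that is not fixed in $F$. Since $G$ meets no facet of $F$, we have $0<x_i<1$ on $G$. By~\eqref{eq:round}, $x_i\le0$ on $G'$. As $G'\subseteq G$, it follows that $G'=\emptyset$.

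Lemma~\ref{lem:face}, applied to $R$ and $\varphi(x)=\beta-a\cdot x$, now gives $R'\cap G=\emptyset$. Thus $a\cdot x<\beta$ on $R'$, and by~\eqref{eq:round} we get $a\cdot x\le\beta-1$ on $R^{(2)}$. Finally, two applications of Lemma~\ref{lem:face} give $Q^{(2)}\cap F\subseteq(Q'\cap F)'\subseteq R^{(2)}$.
\end{proof}

To apply Lemma~\ref{lem:unit} to a face, we must first deal with its facets. Doing this separately for each vector of a scaling sequence would add $\Oh(n)$ rounds per scale, and would bring the logarithm back. We avoid this by letting every face run just two rounds behind its facets.

\begin{lemma}\label{lem:pipeline}
Let $K\subseteq[0,1]^n$ be compact and let $X=K\cap\Z^n$. If $X=\emptyset$, then $K^{(2n)}=\emptyset$. If $X\neq\emptyset$ and $c\in\Z^n$ has a scaling sequence of cost $\Gamma$, then
\[
c\cdot x\le\max_{y\in X}c\cdot y\qquad\text{for all }x\in K^{(2n+2\Gamma)}.
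\]
\end{lemma}

\begin{proof}
Fix a scaling sequence of cost $\Gamma$; for the first claim, take the trivial one. Define pairs $(a_h,s_h)$, for $h=0,\dots,\Gamma$, by listing first $(0,0)$ and then, for $i=1,\dots,L$, the pairs
\[
(c_i,\gamma_i-1),\ (c_i,\gamma_i-2),\ \dots,\ (c_i,0).
\]
For a face $F$ of the cube, let $\opt_F(a)=\max\{a\cdot y:y\in X\cap F\}$. This equals $-\infty$ if $X\cap F=\emptyset$. Say that $F$ is \emph{$h$-settled at time $t$} if
\[
a_h\cdot x\le\opt_F(a_h)+s_h\qquad\text{for all }x\in K^{(t)}\cap F.
\]
When $X\cap F=\emptyset$, this means that $K^{(t)}\cap F=\emptyset$.

We prove by induction on $d+h$ that every face $F$ of dimension $d$ is $h$-settled at time $2d+2h$. Both claims of the lemma follow by taking $F=[0,1]^n$ and $h=\Gamma$.

If $d=0$, then $K\cap F=X\cap F$ and the statement is clear. Let $d\ge1$, and put $t=2d+2h-2$ and $Q=K^{(t)}$. By induction, all facets of $F$ are $h$-settled at time $t$.

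Suppose first that $X\cap F=\emptyset$. Then $Q$ meets no facet of $F$. Lemma~\ref{lem:unit} with $a=0$ and $\beta=0$ gives $Q^{(2)}\cap F=\emptyset$, as required.

Suppose now that $X\cap F\ne\emptyset$. For $h=0$ there is nothing to prove, so let $h\ge1$. By induction, $F$ is $(h-1)$-settled at time $t$. Let $\beta=\opt_F(a_h)+s_h+1$. We check that $a_h\cdot x\le\beta$ for every $x\in Q\cap F$.
\begin{itemize}
\item If pairs $h-1$ and $h$ come from the same index $i$, then $a_{h-1}=a_h$ and $s_{h-1}=s_h+1$. The inequality is then the induction hypothesis.
\item Otherwise, the two pairs are $(c_{i-1},0)$ and $(c_i,\gamma_i-1)$ for some $i$. Let $y\in X\cap F$ maximize $c_{i-1}\cdot y$. By the induction hypothesis, $c_{i-1}\cdot(x-y)\le0$. Since $\mu_i\ge0$ and $\lVert x-y\rVert_\infty\le1$, we get
\[
c_i\cdot(x-y)=\mu_i\,c_{i-1}\cdot(x-y)+(c_i-\mu_ic_{i-1})\cdot(x-y)\le\gamma_i.
\]
Hence $c_i\cdot x\le\opt_F(c_i)+\gamma_i=\beta$.
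\end{itemize}
Moreover, for every facet $H$ of $F$ and every $x\in Q\cap H$, we have $a_h\cdot x\le\opt_H(a_h)+s_h\le\beta-1$. By Lemma~\ref{lem:unit}, $a_h\cdot x\le\beta-1$ on $K^{(t+2)}\cap F$. That is, $F$ is $h$-settled at time $t+2$.
\end{proof}

The main theorem now follows.

\begin{proof}[Proof of Theorem~\ref{th:main}]
If $K_I=\emptyset$, then the rank is at most $2n$ by Lemma~\ref{lem:pipeline}. Otherwise, by Lemma~\ref{lem:normals}, the polytope $K_I$ is defined by inequalities whose normals $c\in\Z^n$ satisfy $\lVert c\rVert_\infty\le n^n$. By Theorem~\ref{th:scaling}, each of these normals has a scaling sequence of cost at most $11n^2+\frac12n\log n+2$.

By Lemma~\ref{lem:pipeline}, all these inequalities hold on $K^{(t)}$ for some $t\le22n^2+n\log n+2n+4$. Hence $K^{(t)}\subseteq K_I$. The opposite inclusion holds because $K^{(t)}$ is convex and contains $K\cap\Z^n$.
\end{proof}

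\begin{proof}[Proof of the upper bounds in Theorems~\ref{th:bits} and~\ref{th:counters}]
The bound $\Oh(n^2)$ follows from Theorem~\ref{th:main}. By Lemma~\ref{lem:pipeline}, we may assume that $X=K\cap\Z^n$ is nonempty.

If $\lVert c\rVert_\infty\le2^\ell$, then $J=\Oh(\ell)$ in Theorem~\ref{th:scaling}. So $c$ has a scaling sequence of cost $\Oh(n\ell)$, and the depth is $\Oh(n\ell)$ by Lemma~\ref{lem:pipeline}.

For Theorem~\ref{th:counters} we may assume that $r\le n$. Let the rows of $A\in\{0,1\}^{r\times n}$ be the counters, and let $Y=\{Ax:x\in X\}\subseteq\{0,\dots,n\}^r$. By Lemma~\ref{lem:normals}, $\conv Y$ is defined by inequalities with integer normals $y$ such that $\lVert y\rVert_\infty\le(rn)^r$.

For each such $y$ with $A^{\mathsf T}y\ne0$, apply Theorem~\ref{th:scaling} with $k=r$. Here $J=\Oh(r\log n)$, so $A^{\mathsf T}y$ has a scaling sequence of cost $\Oh(nr\log r)$. By Lemma~\ref{lem:pipeline}, there is $t=\Oh(nr\log r)$ such that $Ax\in\conv Y$ for all $x\in K^{(t)}$. Therefore every inequality that is valid on $X$ and has its normal in the row space of $A$ holds on $K^{(t)}$.
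\end{proof}

\section{Deep inequalities with few counters}\label{sec:lower}

Both lower bounds come from a single construction.

\begin{theorem}\label{th:lower}
There is a constant $m_0$ with the following property. For all integers $m,n$ with $m_0\le m\le n/8$, there are a rational polytope $K\subseteq[0,1]^n$ and an inequality valid for $K_I$ that has depth $\Omega(nm)$. The normal $c$ of this inequality is an integer vector with $\lVert c\rVert_\infty\le2^{m/6}$, and the inequality uses $\Oh(m/\log m)$ counters.
\end{theorem}

As in~\cite{RS}, the polytope is the convex hull of one fractional point and of the solutions of a knapsack constraint whose weights are hard to approximate. In~\cite{RS} this property comes from independent random weights. We show that it is enough to draw $\Oh(m/\log m)$ random numbers and to expand them to $m$ weights with a detecting matrix.

\begin{lemma}\label{lem:weights}
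For every sufficiently large $m$ there are a prime $M$ with $2^{m/8}\le M\le2^{m/6}$ and a vector $w\in\{0,\dots,M-1\}^m$ such that:
\begin{enumerate}[(a)]
\item $\dist(qw/M)\ge m/13$ for all $q=1,\dots,M-1$;
\item for every residue $s$ modulo $M$ there is $\enc(s)\in\{0,1\}^m$ with $w\cdot\enc(s)\equiv s\pmod M$;
\item $w$ is a linear combination of $\Oh(m/\log m)$ zero-one vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $m$, a prime $M$ in the stated range exists by Bertrand's postulate, and $M>m$. Let $B\in\{0,1\}^{r\times m}$ be the detecting matrix from Theorem~\ref{th:lindstrom}. Draw $y\in\{0,\dots,M-1\}^r$ uniformly at random, and let $w=B^{\mathsf T}y\bmod M$.

We have $w=B^{\mathsf T}y-Mz$ for some $z\in\{0,\dots,r-1\}^m$. Writing the entries of $z$ in binary shows that $w$ is a linear combination of $r+\lceil\log r\rceil$ zero-one vectors. This proves~(c).

Fix $q\in\{1,\dots,M-1\}$ and let $\theta_j=qw_j/M$. For every nonzero $f\in\{-1,0,1\}^m$, the vector $Bf$ is nonzero and has entries of absolute value at most $m<M$. So it is nonzero modulo $M$, and
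\[
\mathbb E\,\exp\Bigl(2\pi i\sum_jf_j\theta_j\Bigr)=\mathbb E\,\exp\bigl(2\pi i\,q\,(y\cdot Bf)/M\bigr)=0.
\]
We now use the classical Riesz product estimate. By convexity, $e^{x/2}\le\cosh\frac12+x\sinh\frac12$ for $|x|\le1$. Therefore
\[
\mathbb E\,\exp\Bigl(\tfrac12\sum_j\cos2\pi\theta_j\Bigr)\le\mathbb E\prod_j\bigl(\cosh\tfrac12+\sinh\tfrac12\cdot\cos2\pi\theta_j\bigr)=\bigl(\cosh\tfrac12\bigr)^m\le e^{m/8}.
\]
The equality holds because, after expanding the product into exponentials, only the term with $f=0$ has nonzero expectation.

By Markov's inequality, $\sum_j\cos2\pi\theta_j\ge m/2$ with probability at most $e^{-m/8}$. Since $Me^{-m/8}<1$, we can fix $y$ so that
\begin{equation}\label{eq:cos}
\sum_{j=1}^m\cos(2\pi qw_j/M)<m/2\qquad\text{for all }q=1,\dots,M-1.
\end{equation}
As $1-\cos2\pi\theta\le2\pi\nd\theta$, this gives $\dist(qw/M)>m/(4\pi)>m/13$, which proves~(a).

By~\eqref{eq:cos} and the inequality of arithmetic and geometric means,
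\[
\Bigl|\prod_j\frac{1+e^{2\pi iqw_j/M}}2\Bigr|^2=\prod_j\frac{1+\cos(2\pi qw_j/M)}2\le(3/4)^m.
\]
By Fourier inversion, the fraction of vectors $x\in\{0,1\}^m$ with $w\cdot x\equiv s\pmod M$ is at least $\frac1M\bigl(1-M(3/4)^{m/2}\bigr)$. This is positive, because $M\le2^{m/6}$ and $(3/4)^{m/2}<2^{-m/5}$. Hence~(b) holds.
\end{proof}

We proceed to the construction. Take $M$ and $w$ from Lemma~\ref{lem:weights}. Let $p=\lfloor n/(4m)\rfloor-1$ and $U=n-2pm-2m$. Then $p\ge1$ and
\begin{equation}\label{eq:U}
2pm+2m\le U\le n\le12pm.
\end{equation}
Define $c\in\Z^n$ by splitting the coordinates as follows.
\begin{enumerate}[(1)]
\item The \emph{main block} has $2pm$ coordinates. Their weights are $p$ copies of $w$, followed by $pm$ weights equal to $M$. We denote this part of $c$ by $\bar c$.
\item Each of two \emph{helper blocks} has $m$ coordinates, with weights $w$.
\item The \emph{filler block} has $U$ coordinates, each of weight $M$. Let $v\in\{0,1\}^n$ be its indicator vector.
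\end{enumerate}
Let $X=\{x\in\{0,1\}^n:c\cdot x\le MU\}$. By Lemma~\ref{lem:weights}(c), this inequality uses $\Oh(m/\log m)$ counters: repeat the zero-one vectors for $w$ on every copy of $w$, and add one counter for the coordinates of weight $M$.

Let $b=\frac1M\sum_s\enc(s)$. For $u\in[0,1]^{2pm}$ define
\[
x(u)=\bigl(u,\ b,\ b,\ \tau(u)\one\bigr),\qquad\text{where}\quad\tau(u)=1-\frac{\bar c\cdot u+2\,w\cdot b}{MU}.
\]
Note that $c\cdot x(u)=MU$.

\begin{lemma}\label{lem:inside}
For every $u\in[0,1]^{2pm}$ we have $x(u)\in\conv X$.
\end{lemma}

\begin{proof}
The map $u\mapsto x(u)$ is affine, so we may assume that $u\in\{0,1\}^{2pm}$. Draw a residue $s$ uniformly at random. Put $u$ on the main block, and put $\enc(s)$ and $\enc(-\bar c\cdot u-s)$ on the helper blocks. The weight so far is $MN$ for some integer $N$ with $0\le N\le2pm+2m\le U$. On the filler block, put a uniformly random vector with exactly $U-N$ ones. The resulting point lies in $X$. Both encoded residues are uniformly distributed, so the expectation of this point is $x(u)$.
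\end{proof}

Let $o=x(\frac12\one)$. Since $\bar c\cdot\frac12\one\ge Mpm/2$, inequality~\eqref{eq:U} gives $\tau(\frac12\one)\le1-\frac1{24}$. Hence
\[
K=\conv\bigl(X\cup\{o+\tfrac1{24}v\}\bigr)
\]
is a rational polytope contained in the cube. Every integer point of $K$ is a vertex of the cube, and hence a vertex of $K$. The added point is not integral, so $K_I=\conv X$.

The next lemma shows that a valid inequality that cuts off $o+\varepsilon v$ must have large coefficients on the filler block. Put $\kappa=pm/26$.

\begin{lemma}\label{lem:critical}
Let $1/M\le\varepsilon\le1/24$ and $a\in\Z^n$. If $a\cdot(o+\varepsilon v)>\max_{x\in X}a\cdot x$, then $a\cdot v\ge\kappa/\varepsilon$.
\end{lemma}

\begin{proof}
Let $\bar a$ be the main block of $a$. Put $\lambda=(a\cdot v)/U$ and $D=\lVert\bar a-\lambda\bar c/M\rVert_1$. By the definition of $x(u)$,
\[
a\cdot x(u)-a\cdot o=(\bar a-\lambda\bar c/M)\cdot(u-\tfrac12\one).
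\]
Maximizing over $u$ and using Lemma~\ref{lem:inside}, we get $\max_{x\in X}a\cdot x\ge a\cdot o+D/2$. The assumption on $a$ thus gives
\begin{equation}\label{eq:D}
D<2\varepsilon\,a\cdot v=2\varepsilon\lambda U.
\end{equation}
In particular $\lambda>0$. Let $q$ be an integer nearest to $\lambda$. The main coordinates of weight $M$ contribute at least $pm|\lambda-q|$ to $D$. The other main coordinates contribute at least $p\dist(qw/M)-pm|\lambda-q|$. There are three cases.
\begin{itemize}
\item If $q=0$, then $D\ge pm\lambda$. By~\eqref{eq:U} and $\varepsilon\le1/24$, this is at least $2\varepsilon\lambda U$, which contradicts~\eqref{eq:D}.
\item If $1\le q<M$, then $D\ge p\dist(qw/M)\ge pm/13$. Now~\eqref{eq:D} gives $a\cdot v>\kappa/\varepsilon$.
\item If $q\ge M$, then $\lambda\ge M/2$. Hence $a\cdot v=\lambda U\ge Mpm\ge\kappa/\varepsilon$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
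Take $m_0$ large enough that $\kappa\ge2$, and let $\varepsilon_t=\frac1{24}(1-1/\kappa)^t$. We have $o+\varepsilon_0v\in K$. Suppose that $o+\varepsilon_tv\in K^{(t)}$ and $\varepsilon_t\ge1/M$. We show that $o+\varepsilon_{t+1}v\in K^{(t+1)}$.

This point lies on the segment between $o\in\conv X$ and $o+\varepsilon_tv$, so it belongs to $K^{(t)}$. Fix $a\in\Z^n$ and let $\beta=\lfloor\max_{x\in K^{(t)}}a\cdot x\rfloor$. Note that $\max_{x\in X}a\cdot x\le\beta$.

If $a\cdot(o+\varepsilon_tv)\le\max_{x\in X}a\cdot x$, then both ends of the segment satisfy $a\cdot x\le\beta$, and so does our point. Otherwise, Lemma~\ref{lem:critical} gives
\[
a\cdot(o+\varepsilon_{t+1}v)=a\cdot(o+\varepsilon_tv)-\frac{\varepsilon_t}{\kappa}\,a\cdot v\le a\cdot(o+\varepsilon_tv)-1\le\beta.
\]
Hence $o+\varepsilon_{t+1}v\in K^{(t+1)}$.

Since $1-1/\kappa\ge e^{-2/\kappa}$, we have $\varepsilon_t\ge1/M$ for all $t\le\frac\kappa2\ln(M/24)$. For these $t$, the set $K^{(t)}$ contains the point $o+\varepsilon_tv$, which violates $c\cdot x\le MU$. By~\eqref{eq:U} we have $\kappa\ge n/312$, and $\ln M=\Theta(m)$. So the depth of this inequality is $\Omega(nm)$.
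\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems~\ref{th:bits} and~\ref{th:counters}]
For Theorem~\ref{th:bits}, apply Theorem~\ref{th:lower} with $m=\min\{\lfloor n/8\rfloor,6\ell\}$. For Theorem~\ref{th:counters}, apply it with $m=\min\{\lfloor n/8\rfloor,\lfloor\alpha r\log r\rfloor\}$, where the constant $\alpha>0$ is small enough that the number of counters, $\Oh(m/\log m)$, is at most $r$.
\end{proof}

The choice $m=\lfloor n/8\rfloor$ recovers the lower bound of~\cite{RS}, which together with Theorem~\ref{th:main} gives Corollary~\ref{cor:main}. We have not tried to optimize the constants, and the leading constant of the maximum rank remains undetermined.

\end{document}
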